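\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[A half-space Bernstein theorem]{Classification of nonlocal minimal graphs over a half space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all $s$-minimal graphs over the half space $\{x_n>0\}\subset\R^n$ that agree with a linear function outside it. The dimension and the order $s\in(0,1)$ are arbitrary, and no sign or growth condition is imposed. Each solution is the sum of the linear function and a monotone function of $x_n$. The solutions form a one-parameter family, indexed by the coefficient of $x_n^{(1+s)/2}$ at infinity, and all of them except the flat one jump across the boundary. As an application, we find the exact asymptotics, of order $\eps^{2/(1-s)}$, of the boundary jump produced in the plane by exterior data of size $\eps$.
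\end{abstract}

\maketitle

\section{Introduction and main results}
\subsection{Background}
This paper concerns the Bernstein problem for nonlocal minimal graphs over a half space:
\begin{equation}\label{main}
\begin{cases}
\cH u(x)=0,&x\in\R^n_+,\\
u(x)=a\cdot x,&x\in\R^n\setminus\R^n_+.
\end{cases}
\end{equation}
Here $n\ge1$, $\R^n_+=\{x=(x',x_n):x_n>0\}$, and $a=(a',a_n)\in\R^n$ is given. For a fixed $s\in(0,1)$, the operator is
\[
\cH u(x)=2\,PV\!\int_{\R^n}G\Big(\frac{u(x)-u(y)}{|x-y|}\Big)\frac{dy}{|x-y|^{n+s}},\qquad
G(q)=\int_0^q\frac{d\tau}{(1+\tau^2)^{\frac{n+1+s}{2}}}.
\]
It is the value at $X=(x,u(x))$ of the nonlocal mean curvature
\begin{equation}\label{curv}
H_E(X)=\lim_{\eps\to0}\int_{|Y-X|>\eps}\frac{\chi_{E^c}(Y)-\chi_E(Y)}{|Y-X|^{n+1+s}}\,dY
\end{equation}
of the subgraph $E=\{x_{n+1}<u(x)\}$. This curvature is the first variation of the $s$-perimeter of Caffarelli, Roquejoffre and Savin \cite{CRS}. The equation $\cH u=0$ is equivalent to the local minimality of $E$, see \cite{Cab,CC,CL}.

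By a \emph{solution} of \eqref{main} we mean a function that satisfies \eqref{main} pointwise, and whose restriction to $\R^n_+$ is $C^2$ and extends continuously to $\overline{\R^n_+}$. This is the class in which the Dirichlet problem is solved in smooth bounded domains \cite{DSV16,CC}. The trace of $u$ from inside is not prescribed, and it may differ from $a\cdot x$.

For the classical minimal surface equation the half-space problem is settled. Edelen and Wang \cite{EW} proved that a minimal graph over a half space with linear boundary values is flat, in every dimension and without growth assumptions. See \cite{JWZ} for solutions of linear growth and \cite{DMYZ} for anisotropic area functionals. For \emph{entire} nonlocal minimal graphs, flatness was proved for $n\le2$ in \cite{SV,FV}, and under bounds on some partial derivatives in \cite{FaV,CFL}.

A boundary changes the nonlocal problem considerably. Dipierro, Savin and Valdinoci \cite{DSV17} discovered that nonlocal minimal graphs may jump at the boundary, a phenomenon they called stickiness. In particular, they showed that in the plane a bump of height $\eps$ in the exterior datum creates a jump of size at least $\eps^{(2+\delta)/(1-s)}$, for any $\delta>0$ and all small $\eps$. Problem \eqref{main} is the blow-up problem at a boundary point. Its one-homogeneous solutions were shown to be flat for $n=1$ in \cite{DSV20a}, and for $n=2$ and $a=0$ in \cite{DSV20b}. The same authors proved that continuity at a boundary point implies differentiability there, first in the plane \cite{DSV20a} and recently in all dimensions \cite{DSV26}. These results concern cones or local behavior. To our knowledge, the solutions of \eqref{main} have not been classified in any dimension.

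Our purpose is to give this classification for all $n$ and $s$. We follow the scheme by which Guo and Zhang \cite{GZ} classified the positive solutions of $(-\Delta)^su=x_n^\alpha u^{-\gamma}$ in a half space. For that singular equation in the local case, see \cite{MMS,GLZ}.

\subsection{Main contributions}
Throughout the paper we write
\[
\sigma=\frac{1+s}{2},\qquad\text{so that}\qquad \sigma-s=1-\sigma=\frac{1-s}{2}.
\]
We begin by producing non-flat solutions.

\begin{theorem}\label{thm:construction}
For every $K\in\R$ there is a function $W_K:\R\to\R$, vanishing on $(-\infty,0]$, such that $U_K(x)=a\cdot x+W_K(x_n)$ is a solution of \eqref{main} and
\[
W_K(t)=Kt^\sigma+O(t^s)\quad\text{as }t\to+\infty.
\]
For $K=0$ we have $W_0\equiv0$.
\end{theorem}

These functions depend also on $s$ and $a$, and they have the following properties.

\begin{theorem}\label{thm:further}
Let $W_K$ be as in Theorem~\ref{thm:construction}.
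\begin{itemize}
\item[(1)] For each $t>0$, the map $K\mapsto W_K(t)$ is continuous and nondecreasing, and
\[
W_{\lambda K}(t)=\lambda^{\frac{2}{1-s}}\,W_K\big(\lambda^{-\frac{2}{1-s}}t\big)\quad\text{for all }\lambda>0.
\]
\item[(2)] On $(0,\infty)$, $W_K$ is strictly increasing if $K>0$ and strictly decreasing if $K<0$.
\item[(3)] If $K\neq0$, then the jump $W_K(0+)$ is nonzero and has the sign of $K$. The map $K\mapsto W_K(0+)$ is a bijection of $\R$.
\end{itemize}
\end{theorem}

Our main result says that this list is complete.

\begin{theorem}\label{thm:classification}
Let $n\ge1$, $s\in(0,1)$, $a\in\R^n$, and let $u$ be any solution of \eqref{main}. Then:
\begin{itemize}
\item[(1)] The function $u(x)-a\cdot x$ depends only on $x_n$.
\item[(2)] There is exactly one $K\in\R$ such that $u=U_K$.
\end{itemize}
\end{theorem}

Thus the jump of a solution is constant along the boundary, and it determines the solution. In particular, \emph{a solution that is continuous at one point of $\partial\R^n_+$ is linear}. This is the nonlocal form of the half-space theorem of Edelen and Wang. Their family $a\cdot x+Kx_n$ corresponds formally to $\sigma=1$.

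Finally, the profiles $W_K$ describe the boundary layer in which stickiness takes place. In the next statement $n=1$ and $a=0$, and we set $J_s=W_1(0+)>0$.

\begin{theorem}\label{thm:sticky}
Let $\varphi\in L^\infty(\R)$ vanish in a neighborhood of $[0,1]$. Let $u_\eps$ solve $\cH u_\eps=0$ in $(0,1)$, with $u_\eps=\eps\varphi$ elsewhere. Set
\[
\kappa=\frac{\sin\pi\sigma}{\pi}\int_{\R\setminus[0,1]}\frac{\varphi(y)\,dy}{|y|\,(y^2-y)^\sigma}.
\]
Then, as $\eps\downarrow0$, the functions $\eps^{-\frac2{1-s}}u_\eps(\eps^{\frac2{1-s}}t)$ converge to $W_\kappa(t)$ uniformly on $(0,R)$, for every $R>0$. In particular, the upper and lower limits of $u_\eps$ at $0+$ both equal
\[
\Big(J_s\sgn(\kappa)\,|\kappa|^{\frac2{1-s}}+o(1)\Big)\,\eps^{\frac2{1-s}}.
\]
\end{theorem}

This removes the loss $\delta$ from the lower bound of \cite{DSV17}, and shows that the resulting exponent is optimal.

\subsection{Key idea}
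The scheme of \cite{GZ} has three parts:
\begin{itemize}
\item extract an ``asymptotic slope'' $K$ from a Green representation;
\item prove one-dimensional symmetry;
\item build one solution of each slope as a monotone limit, and trap an arbitrary solution between those of slopes $K-\eps$ and $K+\eps$.
\end{itemize}

Our operator is nonlinear, but its linearization at a line is a multiple of $(-\Delta)^\sigma$. We show that a planar solution flattens at infinity, and then apply the Green representation to its derivative. This gives the slope.

\begin{lemma}\label{lem:slope}
Let $n=1$ and let $u(t)=at+w(t)$ be a solution of \eqref{main}. Then the limit $K=\lim_{t\to+\infty}t^{-\sigma}w(t)$ exists and is finite.
\end{lemma}

The symmetry is the main difficulty. The Kelvin transform used in \cite{GZ} is not available, and we have no a priori control of $u$, not even of its trace. Instead, we move the subgraph slightly downwards and thicken it by balls of variable radius. At a first contact, the thickening is realized by a map that is conformal at the contact point. Such a map changes the curvature by a controlled amount, whatever the regularity of the surface. The layer uncovered along the flat exterior part changes it by more, so no contact can occur. Near the possible jumps of $u$ we displace the balls sideways, in a direction that depends on the sign of the jump.

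Thickening by variable radii comes from Korevaar's gradient estimate \cite{Kor} and from Caffarelli's enlargement of cones of monotonicity \cite{Caf}. The use of distant parts of a nonlocal minimal graph to bound its slope is in the spirit of Cabr\'e and Cozzi \cite{CC}.

\section{Preliminaries}
The letters $C,c$ denote positive constants that may change from line to line. Problem \eqref{main} is invariant under $u\mapsto u(Rx)/R$, and $u\mapsto-u$ changes $a$ into $-a$.

\subsection{The equation at the jumps}
Let $u$ be a solution of \eqref{main}, with subgraph $E$. Put $w=u-a\cdot x$, and let $\bar w$ be the continuous extension of $w|_{\R^n_+}$ to $\overline{\R^n_+}$. For $X=(x,x_{n+1})$ we define
\[
z(X)=x_{n+1}-a\cdot x,\qquad Q_-=\{x_n\le0,\ z\le0\},\qquad Q_+=\{x_n\le0,\ z\ge0\}.
\]
Then $\partial E$ has measure zero, and
\begin{equation}\label{closures}
\overline E=Q_-\cup\{x_n\ge0,\ z\le\bar w(x)\},\qquad
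\overline{E^c}=Q_+\cup\{x_n\ge0,\ z\ge\bar w(x)\}.
\end{equation}
If $E$ has an interior or exterior tangent ball at a boundary point, then the limit \eqref{curv} exists there in $[-\infty,\infty]$. The next lemma applies also on the vertical parts of $\partial E$.

\begin{lemma}[Curvature inequalities]\label{lem:wall}
\leavevmode
\begin{itemize}
\item[(1)] If $E$ has an exterior tangent ball at $X_0\in\partial E\setminus Q_-$, then $H_E(X_0)\le0$.
\item[(2)] If $E$ has an interior tangent ball at $Y_0\in\partial E\setminus Q_+$, then $H_E(Y_0)\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (2) is part (1) for $-u$. Let $L(A,A')=\int_A\int_{A'}|X-Y|^{-n-1-s}\,dY\,dX$, and let $B$ be a ball centered at $X_0$ and disjoint from $Q_-$. By \cite[Theorem 5.1]{CRS}, applied to $E^c$, part (1) follows from the one-sided minimality condition
\begin{equation}\label{onesided}
L(A,E^c)\le L(A,E\setminus A)\quad\text{for all measurable }A\subset E\cap B.
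\end{equation}
Every such $A$ lies in $\{x_n>0\}$.

Suppose first that $A\subset\{x_n>\delta\}$ for some $\delta>0$. We use the calibration of \cite{Cab}. With $f(X)=x_{n+1}-u(x)$, we have
\[
\int_{|Y-X|>\eps}\frac{\sgn(f(Y)-f(X))}{|X-Y|^{n+1+s}}\,dY\longrightarrow\cH u(x)=0\quad\text{uniformly for }X\in A.
\]
Integrate over $X\in A$. The part where $Y\in A$ cancels by antisymmetry, and the sign is $+1$ for $Y\in E^c$. Letting $\eps\to0$ gives \eqref{onesided}.

For a general $A$, apply this to $A_\delta=A\cap\{x_n>\delta\}$. We get
\[
L(A_\delta,E^c)\le L(A,E\setminus A)+L(A_\delta,A\setminus A_\delta)\le L(A,E\setminus A)+C\delta^{1-s},
\]
and we let $\delta\to0$.
\end{proof}

\subsection{The planar problem}\label{sec:planar}
Let $u=a\cdot x+w(x_n)$ and $\beta=(1+|a'|^2)^{1/2}$. The linear forms $t=x_n$ and $y=(x_{n+1}-a'\cdot x')/\beta$ are orthonormal, and $E$ is the cylinder over the planar set $\{y<(a_nt+w(t))/\beta\}$. Integrating along the flat directions shows that the two curvatures differ by a positive factor. Hence
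\begin{equation}\label{reduction}
u\text{ solves \eqref{main}}\iff \frac{a_nt+w(t)}{\beta}\text{ solves \eqref{main} with $n=1$ and slope }\frac{a_n}{\beta}.
\end{equation}

In the rest of this subsection $n=1$, and all functions are measurable and defined on $\R$. We call $w$ a \emph{profile} if $w=0$ on $(-\infty,0]$, $w\in C^2(0,\infty)$, and $\cH(at+w)=0$ in $(0,\infty)$. A profile gives a solution exactly when it has a finite limit at $0+$.

We shall use two known facts.

\begin{lemma}[Solvability and interior estimates]\label{lem:known}
\leavevmode
\begin{itemize}
\item[(1)] If $I$ is a bounded open interval and $\varphi\in L^\infty_{loc}(\R)$, then there is $u\in C^\infty(I)$ with $\cH u=0$ in $I$ and $u=\varphi$ outside $I$.
\item[(2)] Let $u$ be a $C^2$ solution of $\cH u=0$ in $(t-d,t+d)$, with oscillation at most $Md$ on this interval. Then $u$ is smooth there, and $|u^{(k)}(t)|\le C(k,s,M)\,d^{1-k}$ for all $k\ge1$.
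\end{itemize}
\end{lemma}

Part (1) is proved in \cite{CL}. In (2), the subgraph is a minimizer by \cite{Cab,CL}, and the case $k=1$ is \cite[Theorem 1.1]{CC}. Planar minimizers have no singular points \cite{SV}, so the compactness and flatness theorems of \cite{CRS} and the bootstrap of \cite{BFV} give the bounds for $k\ge2$.

Since $G$ is bounded, (2) and dominated convergence allow us to pass to limits. Namely, if solutions in $I$ are locally uniformly bounded in $I$ and converge pointwise on $\R$, then they converge in $C^\infty_{loc}(I)$, and the limit is a solution in $I$.

The comparison principle needs no information at the endpoints.

\begin{lemma}[Comparison]\label{lem:comparison}
Let $I$ be a bounded open interval and $u,v\in C^2(I)$. If $\cH u\le\cH v$ in $I$ and $u\le v$ outside $I$, then $u\le v$ in $I$.
\end{lemma}

\begin{proof}
Let $D=\{u>v\}\subset I$, and let $D_\delta$ be the set of points of $D$ at distance more than $\delta$ from $\partial I$. The function
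\[
\Theta(t,y)=G\Big(\frac{u(t)-u(y)}{|t-y|}\Big)-G\Big(\frac{v(t)-v(y)}{|t-y|}\Big)
\]
is bounded and antisymmetric, and it is positive on $D\times D^c$. Integrate $\cH u-\cH v\le0$ over $D_\delta$, where the principal values converge uniformly. The contribution of $D_\delta\times D_\delta$ cancels, and so
\[
\int_{D_\delta}\int_{D^c}\frac{\Theta(t,y)}{|t-y|^{1+s}}\,dy\,dt\le C\int_{D_\delta}\int_{D\setminus D_\delta}\frac{dy\,dt}{|t-y|^{1+s}}\le C\delta^{1-s}.
\]
Letting $\delta\to0$ shows that the open set $D$ is empty.
\end{proof}

\begin{lemma}[Maximum principle for the derivative]\label{lem:derivative}
Let $w$ be a profile that is Lipschitz on $\R$. If $|w'|$ attains its supremum at some $t>0$, then $w\equiv0$.
\end{lemma}

\begin{proof}
Let $u=at+w$, write $y=t+r$ in the equation, and differentiate in $t$. This is justified by smoothness for small $|r|$, and by the Lipschitz bound elsewhere. We obtain
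\[
PV\!\int_\R G'\Big(\frac{u(t)-u(t+r)}{|r|}\Big)\frac{w'(t)-w'(t+r)}{|r|^{2+s}}\,dr=0.
\]
The integrand does not change sign, so $w'$ is constant almost everywhere. It vanishes on $(-\infty,0)$, hence everywhere.
\end{proof}

We now linearize. Define $F$ by $G(a+q)-G(a)=G'(a)(q+F(q))$. Then $F(0)=F'(0)=0$ and $F''$ is bounded. If $v$ grows at most linearly and is $C^2$ near $t$, the oddness of $G$ gives
\begin{equation}\label{split}
\cH(at+v)=2G'(a)\,(\cL v+\cN v)
\end{equation}
at $t$, where
\[
\cL v(t)=PV\!\int_\R\frac{v(t)-v(y)}{|t-y|^{2+s}}\,dy,\qquad
\cN v(t)=PV\!\int_\R F\Big(\frac{v(t)-v(y)}{t-y}\Big)\frac{\sgn(t-y)}{|t-y|^{1+s}}\,dy.
\]
The operator $\cL$ is a positive multiple of $(-\Delta)^\sigma$. Since $0<s<\sigma$ and $s-2\sigma=-1$, the formula for powers \cite[Lemma 9.2.2]{CLM} gives
\begin{equation}\label{powers}
\cL(t_+^\sigma)=0,\qquad \cL(t_+^s)=c_0\,t^{-1}\quad\text{for }t>0,\qquad c_0>0.
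\end{equation}

\begin{lemma}[The nonlinear term]\label{lem:nonlinear}
Let $t\in\R$ and $d,\gamma>0$. Suppose that $|v(y)|\le\gamma(d+|y-t|)$ on $\R$. Suppose also that $v$ is $C^3$ on $[t-\frac d2,t+\frac d2]$, with $|v^{(k)}|\le\gamma d^{1-k}$ there for $k=1,2,3$. Then
\[
|\cN v(t)|+d\,|(\cN v)'(t)|\le C(s,a)\,\gamma^2d^{-s}.
\]
\end{lemma}

\begin{proof}
By scaling, assume $d=1$. Let $q(t,y)=(v(t)-v(y))/(t-y)$. Split the integral with a smooth even cutoff $\chi(t-y)$, where $\chi=1$ on $[-\frac18,\frac18]$ and $\chi=0$ outside $[-\frac14,\frac14]$. The near part is
\[
\int_0^{1/4}\big(P(t,-r)-P(t,r)\big)\frac{\chi(r)}{r^{1+s}}\,dr,\qquad P(t,r)=F\Big(\int_0^1v'(t+\tau r)\,d\tau\Big).
\]
Since $|\partial_rP|+|\partial_t\partial_rP|\le C\gamma^2$ and $s<1$, it satisfies the estimate. In the far part we differentiate under the integral sign with $y$ fixed, and use $|q|+|\partial_tq|\le C\gamma$.
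\end{proof}

\subsection{A sliding lemma}
We return to an arbitrary $n\ge1$. For $\xi\in\R^{n-1}$ let $\hat\xi=(\xi,0,a'\cdot\xi)\in\R^{n+1}$. Translation by $\hat\xi$ preserves both $x_n$ and $z$. When $n=1$ we take $\hat\xi=0$. Let $B_1$ be the open unit ball of $\R^{n+1}$, and let
\[
\eta(X)=(1-|X|^2)_+^2.
\]

\begin{lemma}[Sliding]\label{lem:sliding}
For every $\Lambda\ge1$ there is $\theta_0=\theta_0(n,s,|a|,\Lambda)\in(0,1)$ with the following property. Let $u=a\cdot x+w$ solve \eqref{main}, and let $\xi\in\R^{n-1}$ satisfy $\xi\cdot\nabla_{x'}w\le1$ in $\R^n_+$. Let $0<T\le1$ and $0<h\le\theta_0T$. Let $b$ be an affine vector field and $d$ a smooth positive function such that
\begin{equation}\label{structure}
|b|+|Db|+d+|\nabla d|+d\,|D^2d|\le\Lambda,\qquad T+|x_n|+|z|\le\Lambda d\qquad\text{in }B_1.
\end{equation}
For $\mu\ge0$ and $X\in B_1$, denote by $\cB_\mu(X)$ the closed ball with
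\[
\text{center }\ X-T\hat\xi-(T+\mu)e_{n+1}+h\eta(X)b(X)\qquad\text{and radius }\ h\eta(X)d(X).
\]
Assume that
\begin{equation}\label{avoid}
\mu\ge0,\quad X\in\overline E\cap B_1,\quad Y\in\cB_\mu(X)\cap\overline{E^c}\quad\Longrightarrow\quad X\notin Q_-\ \text{ and }\ Y\notin Q_+.
\end{equation}
Then $\cB_0(X)\subset\overline E$ for every $X\in\overline E\cap B_1$.
\end{lemma}

It is essential that $\theta_0$ depends neither on $u$ nor on $\xi$.

\begin{proof}
In this proof $C$ and $c$ depend only on $n,s,|a|,\Lambda$. Write
\[
V=h\eta b,\qquad r=h\eta d,\qquad \tau_\mu=T\hat\xi+(T+\mu)e_{n+1}.
\]
The functions $V$ and $r$ are $C^1$ on $\R^{n+1}$ and vanish outside $B_1$. In $B_1$ they satisfy
\begin{equation}\label{Vr}
|V|+r+|DV|+|\nabla r|\le Ch\sqrt\eta,\qquad |D^2V|+|D^2r|\le Ch/d.
\end{equation}
The assumption on $\xi$ gives
\begin{equation}\label{monotone}
\bar w(x'-T\xi,x_n)\ge\bar w(x)-T,\qquad\text{hence}\qquad\overline E-\tau_\mu\subset\overline E\quad\text{for }\mu\ge0.
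\end{equation}

\medskip\noindent\emph{Step 1: a contact pair.}
Let $\mathcal M$ be the set of $\mu\ge0$ such that $\cB_\mu(X)$ meets $\overline{E^c}$ for some $X\in\overline E\cap B_1$. It is bounded, because $u$ is bounded on bounded sets. It suffices to show that $\mathcal M$ has no positive element. Suppose instead that $\mu_0=\sup\mathcal M>0$.

Choose $\mu_k\to\mu_0$, $X_k\in\overline E\cap B_1$ and $Y_k\in\cB_{\mu_k}(X_k)\cap\overline{E^c}$, with $X_k\to X_0$ and $Y_k\to Y_0$. By \eqref{avoid}, \eqref{closures} and the continuity of $\bar w$,
\[
X_0\in\{x_n\ge0,\ z\le\bar w\},\qquad Y_0\in\{x_n\ge0,\ z\ge\bar w\}.
\]
If $|X_0|=1$, then $Y_0=X_0-\tau_{\mu_0}$. Since $\mu_0>0$, this contradicts the first inequality in \eqref{monotone}. So $X_0\in B_1$ and $Y_0\in\cB_{\mu_0}(X_0)$. By \eqref{avoid}, $X_0\notin Q_-$ and $Y_0\notin Q_+$.

Write $\tau=\tau_{\mu_0}$. By the maximality of $\mu_0$, for each $X\in\overline E\cap B_1$ the interior of $\cB_{\mu_0}(X)$ is disjoint from $\overline{E^c}$. Thus $\cB_{\mu_0}(X)\subset\overline E$, the set $E$ has an interior tangent ball at $Y_0$, and
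\[
Y_0=X_0-\tau+V(X_0)+r(X_0)\nu\quad\text{for some unit vector }\nu.
\]
Moreover, the function $X\mapsto|Y_0-X+\tau-V(X)|-r(X)$ is nonnegative on $\overline E\cap B_1$. It is smooth near $X_0$ and vanishes at $X_0$, where its gradient is $-p$, with
\[
p=\nu+DV(X_0)^T\nu+\nabla r(X_0).
\]
For small $\theta_0$ we have $p\ne0$. So $X_0\in\partial E$, and $E$ has an exterior tangent ball there. Lemma~\ref{lem:wall} now gives
\begin{equation}\label{signs}
H_E(X_0)\le0\le H_E(Y_0).
\end{equation}
Both numbers are finite, thanks to the tangent balls.

\medskip\noindent\emph{Step 2: a map that is conformal at the contact point.}
Put $d_0=d(X_0)$ and $\delta=1-|X_0|^2$. Then $r(X_0)=h\delta^2d_0$ and $|p-\nu|\le Ch\delta$. Let $\lambda=|p|$, and choose a rotation $O$ with $\lambda O^T\nu=p$ and $|\lambda O-I|\le Ch\delta$. The matrix
\[
M=\frac{\lambda O-I-DV(X_0)-\nu\,\nabla r(X_0)^T}{r(X_0)}
\]
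satisfies $M^T\nu=0$ and $|M|\le C/\rho$, where $\rho=\delta d_0/(4\Lambda)$. Fix $\chi\in C_c^\infty(B_1)$ equal to $1$ near the origin, and define
\[
\psi(X)=\chi\Big(\frac{X-X_0}{\rho}\Big)M(X-X_0),\qquad \mathbf m=\frac{\nu+\psi}{|\nu+\psi|}.
\]
Since $\psi\perp\nu$, the denominator is at least $1$. Therefore $\mathbf m(X_0)=\nu$, $D\mathbf m(X_0)=M$, $|D\mathbf m|\le C/\rho$ and $|D^2\mathbf m|\le C/\rho^2$. Also $\mathbf m=\nu$ outside $B_\rho(X_0)$. Set
\[
\Phi(X)=X-\tau+V(X)+r(X)\mathbf m(X).
\]
We have $\Phi(X)\in\cB_{\mu_0}(X)$ for $X\in B_1$, and $\Phi(X)=X-\tau$ otherwise. Together with \eqref{monotone}, this gives
\begin{equation}\label{Phi}
\Phi(\overline E)\subset\overline E,\qquad\Phi(X_0)=Y_0,\qquad D\Phi(X_0)=\lambda O.
\end{equation}

On $B_1\cap B_{d_0/(2\Lambda)}(X_0)$ the function $d$ is comparable to $d_0$. The ball $B_\rho(X_0)$ lies in this set, and there $r\le Ch\delta^2d_0$ and $|\nabla r|\le Ch\delta$. Hence
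\[
r|D\mathbf m|\le Ch,\qquad|\nabla r||D\mathbf m|+r|D^2\mathbf m|\le Ch/d_0.
\]
By \eqref{Vr}, we conclude that $|D\Phi-I|\le Ch$ everywhere, and that $D\Phi$ has Lipschitz constant at most $Ch/d_0$ on $B_{d_0/(2\Lambda)}(X_0)$. So, for small $\theta_0$, the map $\Phi$ is a $C^1$ diffeomorphism of $\R^{n+1}$, and
\begin{equation}\label{modulus}
|D\Phi(X)-\lambda O|\le Ch\,\omega(X)\quad\text{in }\R^{n+1},\qquad\omega(X)=\min\Big\{1,\frac{|X-X_0|}{d_0}\Big\}.
\end{equation}

\medskip\noindent\emph{Step 3: comparison of the curvatures.}
Let $S=\{x_n<-T,\ 0<z<T/2\}$. This layer is disjoint from $\overline E$. Since $|\Phi(X)-X+\tau|\le C\theta_0T$, we have $\Phi(S)\subset\{x_n<0,\ z<0\}\subset E$ for small $\theta_0$. With $f=\chi_{E^c}-\chi_E$, it follows from \eqref{Phi} that
\[
f\circ\Phi\le f-2\chi_S\quad\text{almost everywhere}.
\]
By \eqref{modulus},
\[
\Big|\frac{\det D\Phi(X)}{|\Phi(X)-Y_0|^{n+1+s}}-\frac{\lambda^{-s}}{|X-X_0|^{n+1+s}}\Big|\le\frac{Ch\,\omega(X)}{|X-X_0|^{n+1+s}}.
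\]
Since $0<s<1$, the right-hand side is integrable over $\R^{n+1}$, with integral $Chd_0^{-s}$.

As $\eps\to0$, the set $\Phi(B_\eps(X_0))$ lies between two balls centered at $Y_0$, with radii $\lambda\eps\pm O(\eps^2)$. Removing it instead of $B_{\lambda\eps}(Y_0)$ changes the integral \eqref{curv} by $O(\eps^{1-s})$. We may therefore substitute $Y=\Phi(X)$ in $H_E(Y_0)$, and we find
\[
H_E(Y_0)\le\lambda^{-s}H_E(X_0)+Chd_0^{-s}-c\int_S\frac{dX}{|X-X_0|^{n+1+s}}.
\]
Consider the part of $S$ where $x_n>-T-d_0$ and $x'$ is within distance $d_0$ of the $x'$-component of $X_0$. It has measure $cTd_0^n$. By the second inequality in \eqref{structure}, it lies within distance $Cd_0$ of $X_0$. So the last integral is at least $cTd_0^{-1-s}$. By \eqref{signs},
\[
cT\le Chd_0\le C\Lambda\theta_0T,
\]
which is false when $\theta_0$ is small.
\end{proof}

\section{Existence}\label{sec:existence}
As in \cite{GZ}, we solve the equation in growing intervals with a supersolution as exterior datum on the right. The approximations then decrease.

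\begin{proof}[Proof of Theorem~\ref{thm:construction}]
By \eqref{reduction} we may assume $n=1$.

\medskip\noindent\emph{Step 1: barriers.}
Let $\phi_\pm(t)=t_+^\sigma\pm t_+^s$. For $t\ge1$, Lemma~\ref{lem:nonlinear} applies to $\eps\phi_\pm$ with $d=t$ and $\gamma=C\eps t^{\sigma-1}$. Since $2\sigma-2-s=-1$, it gives $|\cN(\eps\phi_\pm)(t)|\le C\eps^2/t$. By \eqref{powers}, $\cL(\eps\phi_\pm)=\pm c_0\eps/t$. In view of \eqref{split}, we can fix $\eps>0$ such that
\[
\cH(at+\eps\phi_-)\le0\le\cH(at+\eps\phi_+)\quad\text{in }(1,\infty).
\]
By translation, $at+\eps\phi_+(t+1)$ is a supersolution in $(0,\infty)$.

\medskip\noindent\emph{Step 2: a monotone limit.}
For $R>1$, let $at+w_R$ solve the equation in $(0,R)$, with $w_R=0$ for $t\le0$ and $w_R=\eps\phi_+(t+1)$ for $t\ge R$. Lemma~\ref{lem:comparison} in $(0,R)$ gives $0\le w_R\le\eps\phi_+(\cdot+1)$. Since $\phi_-\le0$ on $(-\infty,1]$, the same lemma in $(1,R)$ gives $w_R\ge\eps\phi_-$. If $R'>R$, then $w_{R'}\le w_R$ outside $(0,R)$, and hence everywhere. So $w_R$ decreases to a profile $w_\infty$ with
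\begin{equation}\label{bounds}
\max\{0,\eps\phi_-(t)\}\le w_\infty(t)\le\eps\phi_+(t+1).
\end{equation}
In particular, $w_\infty(t)=\eps t^\sigma+O(t^s)$.

\medskip\noindent\emph{Step 3: the whole family.}
For $K>0$ define
\begin{equation}\label{defW}
W_K(t)=\lambda\,w_\infty(t/\lambda),\qquad\lambda=(K/\eps)^{\frac2{1-s}}.
\end{equation}
Set $W_0=0$. For $K<0$, let $-W_K$ be the profile just constructed for the data $-a$ and $-K$. Each $W_K$ is a profile with the required expansion.

For fixed $t>0$, the map $K\mapsto W_K(t)$ is continuous. This is clear from \eqref{defW} when $K\neq0$. At $K=0$ it follows from \eqref{bounds}, since $\lambda\phi_+(t/\lambda+1)\to0$ as $\lambda\to0$.

\medskip\noindent\emph{Step 4: the limit at $0+$.}
Let $0<K<K'$ and $h>0$. For large $R$ we have $W_K(\cdot-h)\le W_{K'}$ outside $(h,R)$. By Lemma~\ref{lem:comparison}, this holds everywhere. Letting $K'\downarrow K$ shows that $W_K$ is nondecreasing. Hence $W_K(0+)$ exists and is finite. The case $K<0$ is symmetric.
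\end{proof}

The next lemma is the trapping argument of \cite{GZ}.

\begin{lemma}[The slope determines the profile]\label{lem:trap}
If $w$ is a profile and $t^{-\sigma}w(t)\to K\in\R$ as $t\to+\infty$, then $w=W_K$. Moreover, $W_K$ is nondecreasing in $K$.
\end{lemma}

\begin{proof}
Let $K_1<K<K_2$. For large $R$ we have $W_{K_1}\le w\le W_{K_2}$ outside $(0,R)$, and hence everywhere by Lemma~\ref{lem:comparison}. Letting $K_1,K_2\to K$ gives the first claim. Taking $w=W_K$ gives the second.
\end{proof}

\section{Asymptotic estimates}
\begin{proof}[Proof of Lemma~\ref{lem:slope}]
Here the constants may depend on $u$.

\medskip\noindent\emph{Step 1: linear growth.}
Let $\theta_0$ be given by Lemma~\ref{lem:sliding} for $\Lambda=3+|a|$. Put $A=\sup_{(0,1]}|w|$, and fix
\[
T_0>\max\{\theta_0^{-1},\ 1+|a|+A\}.
\]
Suppose that $X\in\overline E$, $Y\in\overline{E^c}$, $\mu\ge0$ and $|Y-X+(T_0+\mu)e_2|\le1$. Then $|Y_1-X_1|\le1$ and $z(Y)<z(X)-A$. If $X\in Q_-$, then $Y_1\le1$ and $z(Y)<-A$. If $Y\in Q_+$, then $X_1\le1$ and $z(X)>A$. Both alternatives contradict \eqref{closures}.

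Thus, for $R\ge T_0$, Lemma~\ref{lem:sliding} applies to $u(Rt)/R$ with $b=0$, $d=1$, $T=T_0/R$ and $h=1/R$. Scale back and let $R\to\infty$. We find that the closed unit disc centered at $X-T_0e_2$ lies in $\overline E$ whenever $X\in\overline E$. Hence $|u(t)-u(t')|\le T_0$ for all $t,t'>0$ with $|t-t'|\le1$. Together with Lemma~\ref{lem:known}(2), this gives
\begin{equation}\label{linear}
|w(t)|\le C(1+t)\quad(t>0),\qquad|w^{(k)}(t)|\le C_kt^{1-k}\quad(t\ge1,\ k\ge1).
\end{equation}

\medskip\noindent\emph{Step 2: flatness at infinity.}
Let $\ell=\limsup_{t\to\infty}|w'(t)|$, and take $R_j\to\infty$ with $|w'(R_j)|\to\ell$. By \eqref{linear}, a subsequence of $w(R_jt)/R_j$ converges to a profile $v$ with $|v(t)|\le Ct_+$, $|v'|\le\ell$ and $|v'(1)|=\ell$. This profile is Lipschitz on $\R$, so Lemma~\ref{lem:derivative} gives $\ell=0$. Consequently the nonincreasing function
\[
m(t)=\sup_{r\ge t}\frac{1+\sup_{(0,r)}|w|}{r},\qquad t\ge1,
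\]
tends to zero at infinity. Note that $m(t)\ge1/t$.

\medskip\noindent\emph{Step 3: the Green representation.}
Let $t\ge2$. The function $y\mapsto w(ty)/t$ is bounded in absolute value by $m(t)(1+|y|)$. By \eqref{linear}, it is bounded in $C^{12}([\frac12,\frac32])$ uniformly in $t$. By interpolation, its $C^3$ norm on that interval is at most $Cm(t)^{3/4}$. Since $\cL w=-\cN w$, Lemma~\ref{lem:nonlinear} yields
\[
|(\cL w)'(t)|\le Cm(t)^{3/2}t^{-2\sigma}.
\]
Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[1,\infty)$. The function $p=(\chi w)'$ and all its derivatives are bounded, so $g=\cL p=(\cL(\chi w))'$ is smooth and bounded. For $t\ge2$, the cutoff changes $(\cL w)'$ by $O(t^{-3-s})$. Since $m(t)\ge1/t$, we get
\begin{equation}\label{gbound}
|g(t)|\le Cm(t)^{3/2}t^{-2\sigma}\quad\text{for }t\ge2.
\end{equation}

The Green function of $\cL$ in $(0,\infty)$ is (see \cite{CLM})
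\[
\Gamma(t,y)=c\,|t-y|^{2\sigma-1}\int_0^{4ty/|t-y|^2}\frac{\tau^{\sigma-1}}{(1+\tau)^{1/2}}\,d\tau.
\]
Since $\sigma>\frac12$, this formula shows that, for some $c_1>0$,
\begin{equation}\label{green}
\Gamma(t,y)\le C\min\{t,y\}^\sigma\max\{t,y\}^{\sigma-1},\qquad\lim_{t\to\infty}t^{1-\sigma}\Gamma(t,y)=c_1y^\sigma.
\end{equation}
By \eqref{gbound} and \eqref{green}, the Green potential of $g$ is bounded and continuous, and it tends to zero at $0+$. Extend it by zero to the left. Its difference with $p$ is bounded, continuous, zero on $(-\infty,0]$, and $\cL$-harmonic in $(0,\infty)$. By the maximum principle, the difference lies between $-\delta t_+^\sigma$ and $\delta t_+^\sigma$ for every $\delta>0$. Therefore
\begin{equation}\label{representation}
w'(t)=\int_0^\infty\Gamma(t,y)g(y)\,dy\quad\text{for }t\ge1.
\end{equation}

\medskip\noindent\emph{Step 4: the slope.}
Let
\[
I(t)=1+\int_1^ty^{-\sigma}m(y)^{3/2}\,dy.
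\]
Since $m$ is nonincreasing, for $r\ge t\ge2$ we have
\begin{equation}\label{Iprop}
m(t)^{3/2}\le Ct^{\sigma-1}I(t),\qquad I(r)\le I(t)+Cr^{1-\sigma}m(t)^{3/2}.
\end{equation}
Split the integral \eqref{representation} at $y=t$, and use \eqref{gbound}, \eqref{green} and \eqref{Iprop}. For $t\ge2$ we obtain
\[
|w'(t)|\le Ct^{\sigma-1}I(t)+Cm(t)^{3/2}\le Ct^{\sigma-1}I(t).
\]
Integration gives $1+\sup_{(0,r)}|w|\le Cr^\sigma I(r)$ for $r\ge2$. Using \eqref{Iprop} again, we find $m(t)\le Ct^{\sigma-1}I(t)$. Hence, for almost every $t\geq2$,
\[
I'(t)=t^{-\sigma}m(t)^{3/2}\le Cm(t)^{1/2}\,\frac{I(t)}{t}.
\]
Since $m\to0$, it follows that $I(t)=O(t^\delta)$ for every $\delta>0$. Then $m(t)=O(t^{\sigma-1+\delta})$, and so $t^{-\sigma}m(t)^{3/2}$ is integrable at infinity. By \eqref{gbound}, $\int_0^\infty y^\sigma|g(y)|\,dy<\infty$.

Finally, \eqref{green} gives $t^{1-\sigma}\Gamma(t,y)\le Cy^\sigma$ for all $t,y>0$. By dominated convergence in \eqref{representation},
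\[
\lim_{t\to\infty}t^{1-\sigma}w'(t)=c_1\int_0^\infty y^\sigma g(y)\,dy=:\sigma K.
\]
This implies $t^{-\sigma}w(t)\to K$.
\end{proof}

\section{Classification of global solutions}
\subsection{One-dimensional symmetry}
We enlarge the set of directions in which $E$ is monotone, by steps of a fixed size.

\begin{proof}[Proof of Theorem~\ref{thm:classification} (1)]
Assume $n\ge2$, let $w=u-a\cdot x$, and consider
\[
\mathcal A=\{\xi\in\R^{n-1}:\ \xi\cdot\nabla_{x'}w\le1\text{ in }\R^n_+\}.
\]
We claim that there is $\theta=\theta(n,s,|a|)>0$ such that
\begin{equation}\label{enlarge}
\xi\in\mathcal A,\quad e\in\R^{n-1},\quad|e|\le1\qquad\Longrightarrow\qquad\xi-\theta e\in\mathcal A.
\end{equation}
Since $0\in\mathcal A$, the claim gives $\mathcal A=\R^{n-1}$, that is, $\nabla_{x'}w\equiv0$.

To prove it, let $T\in(0,1]$ and $h=\theta T$, and set
\[
\zeta=z-\frac T2,\qquad b=\hat e+6\zeta e_n,\qquad d=(x_n^2+\zeta^2+T^2)^{1/2}.
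\]
Then \eqref{structure} holds with some $\Lambda=\Lambda(n,|a|)$. We choose $\theta\le\theta_0$ so small that every $Y\in\cB_\mu(X)$, with $X\in B_1$ and $\mu\ge0$, satisfies
\[
z(Y)\le z(X)-\frac{3T}{4}.
\]
Such a point also satisfies $|Y_n-x_n-6h\eta\zeta|\le h\eta d$, where $x_n,\eta,\zeta,d$ are evaluated at $X$. Note that $0<h\eta<1$, and that $d\le|x_n|+5|\zeta|$ whenever $|\zeta|\ge T/4$.

We now verify \eqref{avoid}. Let $X\in\overline E\cap B_1$ and $Y\in\cB_\mu(X)\cap\overline{E^c}$.
\begin{itemize}
\item Suppose that $X\in Q_-$. Then $z(Y)<0$ and $\zeta\le-T/2$, so
\[
Y_n\le-|x_n|+h\eta\,(|x_n|-|\zeta|)<0.
\]
Thus $Y$ is an interior point of $Q_-$, which contradicts $Y\in\overline{E^c}$.
\item Suppose that $Y\in Q_+$. Then $z(X)\ge3T/4$, so $\zeta\ge T/4$, and $x_n\ge0$ by \eqref{closures}. Hence
\[
Y_n\ge x_n+h\eta\,(\zeta-x_n)>0,
\]
which contradicts $Y\in Q_+$.
\end{itemize}
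By Lemma~\ref{lem:sliding}, the center of $\cB_0(X)$ belongs to $\overline E$ for all $X\in\overline E\cap B_1$.

The solutions $u(Rx)/R$ all have the same set $\mathcal A$. Fix $t>0$ and $X\in\overline E$, and apply the previous conclusion to these solutions with $T=t/R$ and $R>t+|X|$. In the original variables it reads
\[
X-t\hat\xi-te_{n+1}+\theta t\,\eta\Big(\frac XR\Big)\Big(\hat e+\frac{6z(X)-3t}{R}\,e_n\Big)\in\overline E.
\]
Let $R\to\infty$, and take $X=(x,u(x))$ with $x_n>0$. We obtain
\[
w\big(x'-t(\xi-\theta e),x_n\big)\ge w(x)-t\quad\text{for all }t>0.
\]
Differentiating at $t=0$ proves \eqref{enlarge}.
\end{proof}

\subsection{Identification of one-dimensional solutions}
\begin{proof}[Proof of Theorem~\ref{thm:classification} (2)]
By part (1) and \eqref{reduction}, we may assume $n=1$. Lemma~\ref{lem:slope} shows that the profile $w=u-at$ has a finite slope $K$. Lemma~\ref{lem:trap} then gives $w=W_K$. Different values of $K$ give different behavior at infinity, so $K$ is unique.
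\end{proof}

\section{Further properties and stickiness}
\begin{proof}[Proof of Theorem~\ref{thm:further}]
By \eqref{reduction}, assume $n=1$. Part (1) is contained in Step 3 of Section~\ref{sec:existence} and Lemma~\ref{lem:trap}. For (2) and (3), it suffices by symmetry to consider $W=W_K$ with $K>0$.

We know that $W$ is nondecreasing. Suppose that $W(t_0-h)=W(t_0)$ for some $t_0>h>0$. Then $at+W(t-h)$ touches $at+W(t)$ from below at $t_0$, and both functions solve the equation there. Since $G$ is strictly increasing, they agree almost everywhere. This is impossible, as $W\to\infty$. So (2) holds, and $W>0$ on $(0,\infty)$.

For (3), suppose that $W(0+)=0$. By (1), the quotient $W(\rho)/\rho$ increases to some $\ell\in(0,\infty]$ as $\rho\downarrow0$.
\begin{itemize}
\item Case 1: $\ell<\infty$. The profiles $W(\rho t)/\rho$ converge to $\ell t_+$, which is therefore a profile. This contradicts Lemma~\ref{lem:derivative}.
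\item Case 2: $\ell=\infty$. The subgraphs $E_\rho$ of $at+W(\rho t)/\rho$ increase to $E_0=\{t>0\}\cup\{z<0\}$. They eventually contain each compact subset of $\{t>0\}$. For small $\rho$, slide a disc of radius $\frac12$, initially centered at $(2,1)$, to the left until it touches $\partial E_\rho$. Call this disc $D_\rho$, and let $Y_\rho$ be a contact point.

Since $W(0+)=0$, the point $(0,1)$ is not in $\overline{E_\rho}$. So the contact occurs before the disc reaches $\{t=0\}$, and the equation holds at $Y_\rho$:
\[
0=H_{E_\rho}(Y_\rho)=H_{D_\rho}(Y_\rho)-2\int_{E_\rho\setminus D_\rho}\frac{dY}{|Y-Y_\rho|^{2+s}}.
\]
The number $H_{D_\rho}(Y_\rho)$ does not depend on $\rho$. As $\rho\to0$, the center of $D_\rho$ tends to $(\frac12,1)$ and $Y_\rho\to(0,1)$. Fatou's lemma gives $H_{E_0}(0,1)\ge0$. But $E_0$ is the half plane $\{t>0\}$ together with a further set of positive measure, so $H_{E_0}(0,1)<0$.
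\end{itemize}
Hence $W(0+)>0$. By (1), $W_{\pm K}(0+)=K^{2/(1-s)}W_{\pm1}(0+)$ for $K>0$, so the jump is a bijective function of the slope.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sticky}]
Let $\lambda=\eps^{2/(1-s)}$, so that $\lambda^{1-\sigma}=\eps$. Put $\delta=\Lambda\lambda$, where $\Lambda$ is a large constant to be chosen and $\eps$ is small depending on $\Lambda$. The constants $A,C,C_1,c$ in Step 1 depend only on $s$ and $\varphi$.

\medskip\noindent\emph{Step 1: barriers.}
Let $I_\delta=(-\delta,1+\delta)$ and $\varrho(t)=(t+\delta)(1+\delta-t)$. Let $v$ be the $\cL$-harmonic function in $I_\delta$ that equals $\varphi$ outside. By the Poisson formula (see \cite{CLM}),
\[
v=\varrho^\sigma\psi_\delta\ \text{ in }I_\delta,\qquad\psi_\delta(t)=\frac{\sin\pi\sigma}{\pi}\int_{\R\setminus I_\delta}\frac{\varphi(y)\,dy}{|t-y|\,|\varrho(y)|^\sigma}.
\]
The functions $\psi_\delta$ are uniformly bounded in $C^3(\overline{I_\delta})$, and $\psi_\delta(0)\to\kappa$ as $\delta\to0$.

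By \eqref{powers} and rescaling, $\varrho\,\cL(\varrho_+^s)$ has a positive limit at both endpoints of $I_\delta$. Also, $\cL(\varrho_+^\sigma)$ is a positive constant in $I_\delta$. So, for a large constant $A$, the function $\phi=\varrho_+^s+A\varrho_+^\sigma$ satisfies $\cL\phi\ge c/\varrho$ in $I_\delta$. Define
\[
v_\pm=\eps v\pm C_1\eps\delta^{1-\sigma}\phi.
\]
On $I_\delta\setminus(0,1)$ we have $\varphi=0$ and $|v|\le C\varrho^\sigma\le C\delta^{1-\sigma}\varrho^s$. Hence we can fix $C_1$ so that $v_-\le\eps\varphi\le v_+$ outside $(0,1)$.

Let $t\in(0,1)$, and let $d$ be its distance to $\partial I_\delta$. Then $d\ge\delta$, and $d$ is comparable to $\varrho(t)$. Since $\delta^{1-\sigma}d^s\le d^\sigma$, Lemma~\ref{lem:nonlinear} applies to $v_\pm$ with $\gamma=C\eps d^{\sigma-1}$. Therefore
\[
|\cN v_\pm(t)|\le\frac{C\eps^2}{d},\qquad\pm\cL v_\pm(t)\ge\frac{c\,\eps\delta^{1-\sigma}}{d}=\frac{c\Lambda^{1-\sigma}\eps^2}{d}.
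\]
Fix $\Lambda$ so large that $\pm\cH v_\pm\ge0$ in $(0,1)$. Lemma~\ref{lem:comparison} gives $v_-\le u_\eps\le v_+$.

\medskip\noindent\emph{Step 2: the blow-up.}
Let $\hat u_\eps(t)=u_\eps(\lambda t)/\lambda$. Locally uniformly for $t\ge0$,
\[
\frac{v_\pm(\lambda t)}{\lambda}\longrightarrow\kappa(t+\Lambda)^\sigma\pm C_1\Lambda^{1-\sigma}(t+\Lambda)^s.
\]
By Lemma~\ref{lem:known}(2), the functions $\hat u_\eps$ converge along subsequences to profiles. Since $s<\sigma$, each limit has slope $\kappa$. By Lemma~\ref{lem:trap}, $\hat u_\eps\to W:=W_\kappa$ locally uniformly in $(0,\infty)$.

\medskip\noindent\emph{Step 3: convergence up to the boundary.}
Fix $h>0$. Let $f=W+h$ in $(0,1)$ and $f=\hat u_\eps$ elsewhere. Since $\cH W=0$, for $t\in(0,1)$ we have
\[
\cH f(t)=2\int_{\R\setminus(0,1)}\Big[G\Big(\frac{W(t)+h-\hat u_\eps(y)}{|t-y|}\Big)-G\Big(\frac{W(t)-W(y)}{|t-y|}\Big)\Big]\frac{dy}{|t-y|^{1+s}}.
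\]
Let $R>2$. For small $\eps$, we have $\hat u_\eps=0$ on $[-R,0]$ and $\hat u_\eps\le W+h$ on $[1,R]$. So the integrand is nonnegative on these intervals. The interval $[-2,-1]$ contributes at least some $c(h)>0$, independent of $t$, $R$ and $\eps$. The region $|y|>R$ contributes at least $-CR^{-s}$.

Choosing first $R$ large and then $\eps$ small, we get $\cH f\ge0$ in $(0,1)$. Lemma~\ref{lem:comparison} gives $\hat u_\eps\le W+h$ in $(0,1)$, and the bound $\hat u_\eps\ge W-h$ is obtained in the same way. This proves the uniform convergence.

Finally, $W_{-K}=-W_K$ because $a=0$. By Theorem~\ref{thm:further}(1), we conclude that $W_\kappa(0+)=J_s\sgn(\kappa)|\kappa|^{2/(1-s)}$.
\end{proof}

\end{document}
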